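\documentclass{amsproc}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\pu}{{\mathbb P^1}}
\newcommand{\proj}{\mathbb P}
\newcommand{\Ol}{{\mathcal O}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\f}{\varphi}
\DeclareMathOperator{\cone}{NE}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{statement}[theorem]{}

\begin{document}

\begin{abstract}
We prove that a Fano manifold of dimension $n$ which is not a product contains
rational curves of total anticanonical degree at most $n+1$ whose sum lies in the
interior of the cone of curves. The bound is optimal for every Picard number.\\
As a consequence the Kobayashi--Ochiai bound $n+1$ holds for the total index of
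such a manifold, and a Fano manifold of nef complexity $c$ is a product of
projective spaces and of a manifold of Picard number at most $2c$.
\end{abstract}

\title{Fano manifolds and interior curves of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a {\sf Fano manifold}, that is a smooth complex projective variety with
$-K_X$ ample. We denote by $n$ its dimension, by $\rho_X$ its Picard number and by
$i_X$ its {\sf pseudoindex}, the least anticanonical degree of a rational curve.
We call $X$ {\sf indecomposable} if $n>0$ and $X$ is not a product of two varieties
of positive dimension.

By Mori's theorem each extremal ray of the cone of curves $\cone(X)$ contains a
rational curve of anticanonical degree at most $n+1$. It is natural to ask how large
a degree is needed to reach the \emph{interior} of the cone. Mukai's conjecture and
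its variants all express the idea that the degrees in the different directions of
$\cone(X)$ cannot be large at the same time.

The generalized Mukai conjecture $\rho_X\, i_X\le n+\rho_X$ was stated in \cite{BCDD}
and checked in many cases by describing $\cone(X)$, as Chierici and Occhetta did in
\cite{CO} for blow-ups along centers of dimension $i_X$. It has now been proved in
\cite{OAI}, and the manifolds which miss equality by one are classified in \cite{Li}.
In parallel, Gongyo \cite{Go} introduced the {\sf total index}
$$\tau_X=\sup\Big\{\sum a_j\ \Big|\ -K_X\equiv\sum a_jL_j,\ a_j\in\mathbb Q_{>0},\
L_j\not\equiv0 \text{ nef and Cartier}\Big\}.$$
The inequality $\tau_X\le n+\rho_X$, with equality only for products of projective
spaces, is proved in \cite{Eetal}, and Watanabe \cite{Wa} has classified the klt Fano
varieties whose {\sf nef complexity} $c_X=n+\rho_X-\tau_X$ is less than two.
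Related bounds and decompositions for toric nef-partitions can be found in \cite{BN}.

In all these results the bound is $n+\rho_X$, and the structure of $X$ is described
when it is attained or almost attained. We show that, for the degree of an interior
class and for the total index, the Picard number can be replaced by the number of
factors of $X$.

\begin{theorem}\label{main}
Let $X$ be an indecomposable Fano manifold of dimension $n$. Then there exist
rational curves $C_1,\dots,C_k$ on $X$ such that $[C_1]+\dots+[C_k]$ lies in the
interior of $\cone(X)$ and
$$-K_X\cdot(C_1+\dots+C_k)\le n+1.$$
For a product of $p$ indecomposable Fano manifolds the same holds with the bound $n+p$.
\end{theorem}

There is no assumption on the pseudoindex or on the contractions of $X$.
The theorem is proved together with a relative version, which is a splitting criterion.

\begin{theorem}\label{relative}
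Let $X$ be an indecomposable Fano manifold and let $f\colon X\to Y$ be a contraction
with $0<\dim Y<\dim X$. Then there exist rational curves $C_1,\dots,C_k$ on $X$ such
that $f_*(C_1+\dots+C_k)$ lies in the interior of $\cone(Y)$ and
$-K_X\cdot(C_1+\dots+C_k)\le\dim Y$.
\end{theorem}

The first consequence extends the bound on the index of Kobayashi and Ochiai
\cite{KO} to the total index, and applies to every value of the nef complexity.

\begin{corollary}\label{total}
An indecomposable Fano manifold satisfies $\tau_X\le n+1$. Every Fano manifold $X$ is
a product of at least $\rho_X-c_X$ factors, and
$X\simeq X'\times\proj^{n_1}\times\dots\times\proj^{n_q}$ with $q\ge0$ and
$\rho_{X'}\le 2c_X$.
\end{corollary}

\begin{corollary}\label{lengths}
Let $X$ be a product of $p$ indecomposable Fano manifolds. Assume that the rational
curves of minimal degree $l(R)$ in the extremal rays $R$ give a basis of the lattice
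spanned by the classes of rational curves. Then
$$\rho_X\, i_X\le\sum_R l(R)\le n+p.$$
\end{corollary}

The bounds $n+1$ and $\dim Y$ are attained for every $\rho_X\ge2$ and every $i_X\ge2$
(Example \ref{sharp}). Some assumption on the cone is needed in Corollary
\ref{lengths}, as del Pezzo surfaces show. We do not know whether $\rho_Xi_X\le n+p$
holds for all Fano manifolds with $i_X\ge2$.

Our starting point is the method of minimal horizontal families, which goes back to
\cite{KMM} and \cite{Wi} and is developed in \cite{BCDD,ACO,Oc,CO}. It produces $k$
families whose degrees $d_j$ satisfy $\sum(d_j-1)\le n$, so one unit is lost for each
family. We recover these units by measuring, factor by factor, in which directions of
a fiber a horizontal curve can be moved. We do not use the results of
\cite{OAI,Eetal,Wa}.

Section 3 contains two tools, a rigidity lemma for horizontal curves and a criterion
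for a contraction to be a product. In section 4 we set up an induction on the
dimension, which is carried out in section 5. The results above are deduced in
section 6.

\section{Background material}

\subsection{Fano-Mori contractions}
On a Fano manifold $X$ the cone $\cone(X)$ is spanned by finitely many rational
curves. Every face $F$ has a contraction $\f_F$, a morphism with connected fibers onto
a normal projective variety which contracts exactly the curves with class in $F$.
We denote by $\kappa(F)$ the dimension of its target. The faces $0$ and $\cone(X)$
are allowed.

A Fano manifold is simply connected, has $H^1(\Ol_X)=0$, and its numerically trivial
line bundles are trivial. The cone of a product of Fano manifolds is the product of
their cones, so its faces and its contractions are products too.

We will use two standard facts.
\begin{itemize}
\item {\sf Rigidity.} If $P$ is connected and projective, $B$ is a complete curve and
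a morphism $P\times B\to X$ contracts one of the curves $\{p\}\times B$, then it
contracts all of them.
\item {\sf Negativity.} If a generically finite rational map from a smooth projective
surface is regular along a curve $\sigma$ and contracts it, then $\sigma^2<0$.
\end{itemize}

We fix a countable algebraically closed field $k\subset\mathbb C$ over which $X$, its
contractions and the fibrations under discussion are defined. A point of an
irreducible $k$-variety is {\sf generic} if it lies in no proper closed subset defined
over $k$. The same word is used over larger countable fields.

\subsection{Families of rational curves}
We follow the notation of \cite{Ko}. A {\sf cycle} will always be an effective
$1$-cycle with integer coefficients and rational components, and its {\sf degree} is
the anticanonical one. A {\sf family} is an irreducible component $V$ of
$\mathrm{RatCurves}^n(X)$. It carries a universal $\pu$-bundle $U\to V$, and
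$\dim V\ge n+\deg V-3$ by \cite[II.1.2]{Ko}.

A {\sf fibration} of $X$ is a smooth proper morphism with connected fibers
$\pi\colon X^0\to Z$, where $X^0\subset X$ is dense and open and $Z$ is
quasi-projective of positive dimension. We shrink $Z$ freely. The fibers are Fano
manifolds, with anticanonical bundle the restriction of $-K_X$. A curve is
{\sf horizontal} if it meets $X^0$ and is not contained in a fiber. A family is
{\sf horizontal dominating} if its general member is horizontal and its locus
dominates $Z$, and it is {\sf minimal} if it has the least degree among such families.

\begin{theorem}[{\cite[Theorem 2.1]{KMM}}]
Every fibration of a Fano manifold admits a horizontal dominating family.
\end{theorem}

\section{Horizontal families and products}

The first lemma is a form of bend-and-break; its argument is classical.

\begin{lemma}\label{bb}
Let $V$ be a minimal horizontal dominating family for a fibration $\pi$ of a Fano
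manifold $X$, and let $G\ne G'$ be the fibers over two generic points of $Z$.
\begin{itemize}
\item[\rm(a)] The curves of $V$ which meet $G$ form a proper family.
\item[\rm(b)] Let $B$ be a smooth complete curve mapping to $V$. If the ruled surface
$U\times_VB$ has sections $\sigma_0,\sigma_1$ mapping to $G,G'$ respectively, then
$\sigma_0\equiv\sigma_1$ and $\sigma_0^2=0$.
\item[\rm(c)] Only finitely many curves of $V$ meet $G$, $G'$ and a given curve of $V$.
In particular only finitely many meet $G$ and $G'$ and pass through a given point.
\end{itemize}
\end{lemma}

\begin{proof}
The closure of the preimage of a suitable hyperplane section of $Z$ is a divisor $D$
disjoint from $G$ and $G'$, with $D\cdot V>0$.

A limit of curves of $V$ which meets $G$ is connected and is not contained in $G$, so
it has a horizontal component meeting $G$. Since $G$ is generic, this component
belongs to a horizontal dominating family. By minimality it is the whole cycle, and
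(a) follows.

In (b) the class $\sigma_1-\sigma_0$ is a multiple of the ruling and has degree zero
on $D$. Hence it vanishes, and $\sigma_0^2=\sigma_0\cdot\sigma_1=0$.

If (c) fails, by (a) we find a surface as in (b), with $B\to V$ nonconstant and with
a section $\sigma$ mapping to the given curve. As $\sigma_0-\sigma$ is a multiple of
the ruling, the class in $X$ of $\sigma_0$ is a multiple of $[V]$. It has degree zero
on $D$, so $\sigma_0$ is contracted in $X$. This contradicts (b) and negativity.
\end{proof}

Now let $f\colon X\to Y$ be a contraction of a Fano manifold and let $T$ be a general
fiber, of dimension $r>0$. Let $\cH$ be the quasi-projective scheme of the morphisms
$T\to X$ which induce on $N_1(T)$ the same map as the inclusion. They are finite, and
their images are contracted by $f$.

\begin{definition}
A nonzero class $\beta$ is {\sf clean} if no cycle of class $\beta$ has a component
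contracted by $f$. A {\sf link} is a morphism $\psi\colon T\times\pu\to X$ such that
$\psi_0=\psi(\,\cdot\,,0)$ belongs to $\cH$ and $\psi_*[\{t\}\times\pu]$ is clean.
We say that it joins $\psi_0$ to $\psi_\infty\in\cH$.
\end{definition}

\begin{lemma}\label{extend}
Let $B$ be a smooth curve, let $b\in B$, and let $\psi$ be a family of links
parametrized by $B\setminus b$. If $\psi_0\colon B\setminus b\to\cH$ extends to $B$,
then so does $\psi_\infty$.
\end{lemma}

\begin{proof}
Let $\beta$ be the class of the links. Marking $0$ and $\infty$ we get a rational map
from $T\times B$ to the space of stable maps $\overline M_{0,2}(X,\beta)$ \cite{FP}.
It is enough to prove that it is a morphism, and by Zariski's Main Theorem it is
enough to prove that its graph has a finite fiber over every point $(t,b)$.

The composition with $\overline M_{0,2}(X,\beta)\to\overline M_{0,2}(Y,f_*\beta)$
depends only on the point of $B$; let $C\to Y$ be its limit at $b$. Since $\beta$ is
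clean, a stable map of class $\beta$ remains stable when composed with $f$. So the
points of the fiber over $(t,b)$ are represented by lifts $C\to X$ of the fixed map
$C\to Y$, and they send the first marked point to $\psi_0(b)(t)$. A complete curve of
such points gives, after a finite base change, a morphism $C\times B'\to X$
contracting the first marked section. By rigidity the family is constant.
\end{proof}

\begin{proposition}\label{split}
Consider the maps in $\cH$ which are joined to the inclusion by a finite sequence of
links. If their images cover the complement of a countable union of proper closed
subsets of $X$, then $X\simeq T\times W$ for some variety $W$.
\end{proposition}

\begin{proof}
The links which start in a given complete subvariety of $\cH$ form countably many
irreducible families. By Lemma \ref{extend}, the set of endpoints of each family has
complete closure in $\cH$. By induction the maps in the statement lie in countably
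many complete irreducible subvarieties of $\cH$, and the images of the members of one
of them, $\overline W$, cover $X$. Let $W$ be its normalization and
$\Psi\colon T\times W\to X$ the evaluation.

Write $\Psi^*(-K_X)=-K_T\boxtimes M$, with $M$ nef. A curve contracted by $\Psi$ has
the form $\{t\}\times B$, and by rigidity $B\to\cH$ is then constant, which is
impossible. So $\Psi$ is finite. For general $w$ the map $\Psi_w$ is finite onto a
general fiber of $f$, which has the same anticanonical degree as $T$, so it is an
isomorphism onto this fiber. Therefore $\Psi$ has the same degree $\delta$ as the
induced map $W\to Y$.

Let $R$ be the normalization of a component of $W\times_YW$ which dominates $Y$.
For general $(w,w')\in R$ we have an automorphism $a=\Psi_{w'}^{-1}\Psi_w$ of $T$.
The closure of the union of the graphs lies in $\{\Psi_w(t)=\Psi_{w'}(t')\}$, so it is
finite and birational over $T\times R$. Hence $a$ is a morphism $T\times R\to T$.
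Write $a^*(-K_T)=-K_T\boxtimes M'$. The $(r+1)$-th power of this class vanishes, so
$M'\equiv0$, and $a$ does not depend on the point of $R$.

It follows that the group $\Gamma$ of the $a\in\Aut(T)$ with
$\overline W\circ a=\overline W$ acts simply transitively on the general fiber of
$W\to Y$, and that $\Psi$ is the quotient by the action
$(t,w)\mapsto(a^{-1}t,w\circ a)$. A nontrivial element acts nontrivially on both
factors, so its fixed locus has codimension at least two. By purity of the branch
locus $\Psi$ is \'etale, and $\delta=1$ because $X$ is simply connected.
\end{proof}

\section{Heavy faces and their fibrations}

For a face $F$ of $\cone(X)$ and a cycle $\gamma$ we denote by $F+\gamma$ the smallest
face containing $F$ and $[\gamma]$.

\begin{definition}
A cycle $\gamma$ is {\sf $F$-full} if $F+\gamma=\cone(X)$, and $m(F)$ is the least
degree of an $F$-full cycle. A rational curve is {\sf $F$-good} if it is a component
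of an $F$-full cycle of degree $m(F)$. The face $F$ is {\sf heavy} if
$m(F)>\kappa(F)$.
\end{definition}

The face $\cone(X)$ has $m=\kappa=0$, so heavy faces have $\kappa>0$. If a cycle is
numerically equivalent to an $F$-good curve, then all its components are $F$-good,
and none of them has class in $F$, since it could be omitted. In particular the
classes of $F$-good curves are clean for $\f_F$.

We will prove the following statement by induction on the dimension.

\begin{theorem}\label{heavy}
Let $X$ be an indecomposable Fano manifold of dimension $n$ and let $F$ be a heavy
face. Then $\kappa(F)=n$, $m(F)=n+1$, and any two points of $X$ are joined by a chain
of $F$-good curves.
\end{theorem}

Call a heavy face $F$ {\sf critical} if no face $F'\supset F$ with
$\kappa(F')<\kappa(F)$ is heavy. Every heavy face lies in a critical one. If the
theorem holds for critical faces, then all heavy faces have $\kappa=n$, and so all of
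them are critical. We can thus work in the following setting.

\begin{statement}\label{setup}
{\it $X$ is an indecomposable Fano manifold of dimension $n$, Theorem \ref{heavy}
holds in lower dimension, $F$ is a critical face and $f=\f_F$. For a face $F'\supset F$
we set $h(F')=\kappa(F)-\kappa(F')$.}
\end{statement}

\begin{lemma}\label{key}
Let $\gamma$ be a cycle with $h(F+\gamma)>0$. Then $\deg\gamma\ge h(F+\gamma)+1$.
If equality holds, then $m(F)=\kappa(F)+1$ and the components of $\gamma$ are $F$-good.
\end{lemma}

\begin{proof}
Adding to $\gamma$ an $(F+\gamma)$-full cycle of least degree we get
\[\kappa(F)+1\le m(F)\le\deg\gamma+m(F+\gamma)\le\deg\gamma+\kappa(F+\gamma).\qedhere\]
\end{proof}

A fibration is {\sf admissible} if its fiber through a generic point contains the
fiber of $f$ through that point. For instance $f$ itself defines one.

\begin{lemma}\label{fibers}
The generic fiber $G$ of an admissible fibration is a product
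$T_0\times T_1\times\dots\times T_s$, where $T_0$ is a general fiber of $f$ and
$T_1,\dots,T_s$ are indecomposable. Set $t_j=\dim T_j$. For $j\ge1$ let
$E_j\subset\cone(T_j)$ be the preimage of $F$, and let $F_j$ be the smallest face
containing $F$ and the image of $\cone(T_j)$. Then
\begin{itemize}
\item[\rm(a)] $m(E_j)=t_j+1$ and $h(F_j)=t_j$;
\item[\rm(b)] $T_j$ is chain connected by $E_j$-good curves, and these are $F$-good.
\end{itemize}
\end{lemma}

\begin{proof}
Write $G$ as a product of indecomposable factors. The preimage of $F$ in $\cone(G)$ is
a face, hence a product of faces. Let $T_0$ be the product of the factors for which
this face is the whole cone, and let $T_1,\dots,T_s$ be the other factors, so that
$\kappa(E_j)>0$.

Let $\gamma_j$ be any $E_j$-full cycle of degree $m(E_j)$. Then $F+\gamma_j=F_j$.
Comparing the fibers of $f$ and of $\f_{F_j}$ through a generic point of $G$ we get
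$h(F_j)\ge\kappa(E_j)$. By Lemma \ref{key}
$$m(E_j)\ge h(F_j)+1\ge\kappa(E_j)+1,$$
so $E_j$ is heavy. By induction $\kappa(E_j)=t_j$, $m(E_j)=t_j+1$ and $T_j$ is chain
connected by $E_j$-good curves. Hence $T_0$ is a general fiber of $f$, and the two
inequalities are equalities. The last assertion is the equality case of Lemma \ref{key}.
\end{proof}

We order the factors so that $t_1\ge\dots\ge t_s$, and we call
$(t_1,\dots,t_s,0,0,\dots)$ the {\sf type} of the fibration. We set $F_0=F$.

Two generic points of $Z$ are exchanged by an automorphism of $\mathbb C$ over $k$, so
the lemma holds for all generic fibers with the same faces $F_j$. Let
$\mathcal F_j\subset T_{X^0/Z}$ be the saturated subsheaf tangent to the general fibers
of $\f_{F_j}$, which are $T_0$ for $j=0$ and $T_0\times T_j$ for $j\ge1$ by (a).
The divisors $D_0=c_1(\mathcal F_0)$ and $D_j=c_1(\mathcal F_j)-D_0$ extend to $X$, and
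$D_j$ restricts on every generic fiber to the pull-back of $-K_{T_j}$.

For $A\subset\{0,\dots,s\}$ the divisor $\sum_{j\notin A}D_j$ therefore defines, after
shrinking $Z$, a smooth proper morphism $\pi_A\colon X^0\to Z_A$ over $Z$. We call its
fibers {\sf $A$-slices}. In a generic fiber of $\pi$ they are the subvarieties
$\prod_{j\in A}T_j\times\{\mathrm{point}\}$. Their dimension is
$t_A=\sum_{j\in A}t_j$.

\section{Manifolds with a heavy face}

\begin{proof}[Proof of Theorem \ref{heavy}]
We work in the setting \ref{setup}. Choose an admissible fibration
$\pi\colon X^0\to Z$ whose type is maximal in the lexicographic order, and a minimal
horizontal dominating family $V$, of degree $d$. We keep the notation of section 4.
\par\medskip

{\bf Step 1}\quad\emph{The curves of $V$ are $F$-good, and $m(F)=\kappa(F)+1$.}
\par\medskip
Let $u=(C,x_0,x_1)$ be a generic point of $U_2=U\times_VU$; we also write $x_0,x_1$
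for the images of the marked points in $X$. They lie in distinct generic fibers $G,G'$
of $\pi$. The image of $U_2$ in $Z\times Z$ has dimension $\dim Z+e$ for some $e\ge1$.
Let $\Sigma$ be the component through $u$ of the fiber of this map. By Lemma \ref{bb},
$\Sigma$ is complete and the first marked point maps it finitely onto a subvariety
$S\subset G$. Since $\dim U_2\ge n+d-1$ we have
\begin{equation}\label{codim}
\operatorname{codim}_GS\le e+1-d.
\end{equation}

If $S\ne G$, take the least $j\ge0$ such that $S$ is not a union of $\{j\}$-slices and
project $S$ to the product of the other factors. The codimension drops. Repeat until
the image is everything, and let $J$ be the set of the indices removed. Then
$|J|\le\operatorname{codim}_GS$ and $S$ surjects onto $\prod_{j\notin J}T_j$.
Set $i=\min J$, or $i=s+1$ if $J$ is empty. Then $S$ is a union of
$\{0,\dots,i-1\}$-slices.

Let $A$ contain $A_0=J\cup\{0\}$. Let $\Gamma_A\subset X\times X$ be the closure of the
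set of pairs $(x,x')$ with $x$ in the $A$-slice of $x_0$ and $x'$ in the $A$-slice of
$x_1$, for varying $u$. By the choice of $J$ the image of $U_2$ in $Z_A\times Z$
dominates $Z_A$ and has dimension $\dim Z_A+e$. So the irreducible variety $\Gamma_A$
dominates $X$ and has dimension at least $n+e+t_A$.

Let $F_A$ be the smallest face containing $[V]$ and the $F_j$ with $j\in A$. Its
contraction identifies the two points of each pair in $\Gamma_A$, hence
\begin{equation}\label{drop}
h(F_A)\ge e+t_A-t_0.
\end{equation}
Call $A$ {\sf tight} if $F_A=F+\gamma$ for a cycle $\gamma$ with
$\deg\gamma\le e+t_A-t_0+1$. By Lemma \ref{key}, both this inequality and (\ref{drop})
are then equalities. In particular, if $A$ is tight, $\Gamma_A$ is the main component
of the fiber product of $\f_{F_A}$ with itself.

With $\gamma_j$ as in the proof of Lemma \ref{fibers}, set
$$\gamma_V=C+\sum_{j\in J\setminus\{0\}}\gamma_j.$$
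Then $F+\gamma_V=F_{A_0}$, and by (\ref{codim})
$$\deg\gamma_V\le e+1-|J|+\sum_{j\in J\setminus\{0\}}(t_j+1)\le e+t_{A_0}-t_0+1,$$
where the last inequality is strict if $0\in J$. Therefore $A_0$ is tight and
$0\notin J$, that is $i\ge1$. The claim is the equality case of Lemma \ref{key}.
\par\medskip

{\bf Step 2}\quad\emph{Let $P$ and $P'$ be the $\{0,\dots,i-1\}$-slices through $x_0$
and $x_1$. There is a family $\psi\colon P\times\pu\to X$ of curves of $V$ such that
$\psi_0$ is the inclusion and $\psi_\infty$ is an isomorphism onto $P'$, which sends
$x_0$ to $x_1$ and $\{j\}$-slices to $\{j\}$-slices.}
\par\medskip
Write $\pi_P=\pi_{\{0,\dots,i-1\}}$. Let $\Sigma'$ be the component through $u$ of the
preimage of $P\subset S$ in $\Sigma$. It is finite and surjective over $P$.
Take a complete curve in $\Sigma'$ through $u$ and the ruled surface over its
normalization. The map $\pi_P$ is regular along the section $\sigma_0$ and contracts
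it, and $\sigma_0^2=0$ by Lemma \ref{bb}. By negativity $\pi_P$ maps the surface to a
curve. Hence all the curves of $\Sigma'$ have the same image as $C$ under $\pi_P$.

All the curves of $V$ with this image meet $G$ and $G'$, so by Lemma \ref{bb} (c) only
finitely many of them meet $C$. They are defined over the algebraic closure of $k(C)$,
and $x_0$ is a generic point of $C$ over this field. So $x_0$ is a smooth point of $C$
and lies on none of the others. It follows that the image of $\Sigma'$ in $U$, obtained
by forgetting the second point, is finite and birational over $P$. Its normalization
is thus $P$.

We obtain a $\pu$-bundle of curves of $V$ over $P$, with a section which maps
identically to $P$. The normal bundle of the section is numerically trivial by Lemma
\ref{bb} (b). Since $P$ is Fano, the bundle is $P\times\pu$ and the section is
$P\times\{0\}$. The second marked point maps $\Sigma'$ to a complete subvariety
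disjoint from $P\times\{0\}$, which we may assume to be $P\times\{\infty\}$.

The map $\psi_\infty\colon P\to G'$ induces the same map to $N_1(X)$ as the inclusion.
So it is finite and, as we see by intersecting with the divisors $D_j$, it sends
$\{j\}$-slices to $\{j\}$-slices and $P$ to $P'$. It has degree one because $P$ and
$P'$ have the same anticanonical degree.
\par\medskip

{\bf Step 3}\quad\emph{Construction of a rational map $\pi'\colon X\dashrightarrow Z'$.}
\par\medskip
Set $A'=A_0\cup\{1,\dots,i-1\}$, and choose a tight set $A$ with
$A_0\subset A\subset A'$ which is maximal for inclusion. Set $\f=\f_{F_A}$, and let
$Q_x$ be the $(A'\setminus A)$-slice through a point $x$.

A generic pair $(x,x')$ in a fiber of $\f$ is a generic point of $\Gamma_A$, so it
comes from a generic $u$. Using the product structures of $G$ and $G'$ and Step 2 we
get isomorphisms
\begin{equation}\label{iso}
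Q_x\simeq Q_{x_0}\simeq Q_{x_1}\simeq Q_{x'}.
\end{equation}
They preserve the classes of curves in $N_1(X)$. They commute with $\f$, because $\f$
contracts the $A$-slices and the curves of $V$.

Therefore the rational map $\pi'\colon x\mapsto\f(Q_x)$, with values in a Chow variety,
factors through $\f$. It also factors through $\pi_{A'\setminus A}$. Let $Z'$ be the
closure of its image. The closure $L$ of its fiber through a generic point $x$ is the
main component of $\f^{-1}(\f(Q_x))$. A general fiber of $\f$ has dimension $e+t_A$ and
its image in $Z$ has dimension $e$, so $\f$ is generically finite on $Q_x$, and
\begin{equation}\label{leaf}
\dim L=e+t_{A'}.
\end{equation}
\par\medskip

{\bf Step 4}\quad\emph{The map $\pi'$ is regular along $L$.}
\par\medskip
Set $Q=Q_x$. Let $\Theta$ be the quasi-projective scheme of the morphisms
$\theta\colon Q\to X$ which satisfy $\f\circ\theta=\f|_Q$ and induce on $N_1(Q)$ the
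same map as the inclusion. By (\ref{iso}) their images cover a dense subset of $L$.

We claim that $\Theta$ is complete. Otherwise there are a smooth curve $B$, a point
$b\in B$ and a family in $\Theta$ over $B\setminus b$ such that
$Q\times B\dashrightarrow X$ is not regular. Its base locus is a nonempty proper closed
subset of $Q\times\{b\}$. By Lemma \ref{fibers} (b), for some $j\in A'\setminus A$
there is an $E_j$-good curve $N$, in a $\{j\}$-slice of $Q$, which meets the base locus
without being contained in it.

On the normalization of $N\times B$ the base locus is finite and nonempty. Resolving
it and taking the fiber over $b$ we get $N\equiv N_1+N_2$, where $N_1$ and $N_2$ are
cycles and $N_2\ne0$ comes from the exceptional curves. The composition of the family
with $\f$ is regular on $Q\times B$, so $[N_2]\in F_A$.

Let $\gamma$ be a cycle which shows that $A$ is tight, and choose $\gamma_j$ containing
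$N$. The cycle $\gamma'=\gamma+N_1+(\gamma_j-N)$ has degree at most $\deg\gamma+t_j$.
The face $F+\gamma'$ contains $F_A$, hence $[N_2]$, hence $[N]$, so it is
$F_{A\cup\{j\}}$. Thus $A\cup\{j\}$ is tight, against the choice of $A$. This proves
the claim, and shows that the images $\theta(Q)$ cover all of $L$.

Consider the linear system without fixed components which defines $\pi'$, and a member
$D$ not containing $x$. Since $\pi'$ factors through $\f$ and through
$\pi_{A'\setminus A}$, and $x$ is generic, $D$ is disjoint from $\f^{-1}(\f(x))$ and
from $Q$. Hence for every $\theta\in\Theta$ we have $\theta(x)\notin D$ and
$\theta^*D\equiv0$, so $\theta(Q)\cap D=\emptyset$. It follows that $L\cap D=\emptyset$.
\par\medskip

{\bf Step 5}\quad\emph{$Z'$ is a point, and $e=\dim Z$.}
\par\medskip
Assume that $\dim Z'>0$. By Step 4 the map $\pi'$ is an admissible fibration. We show
that its type is greater than the type of $\pi$.

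Let $(x,x')$ be a generic point of $\Gamma_{A_0}$, coming from $u=(C,x_0,x_1)$, and let
$K\subset L$ be the fiber of $\f_{F_{A_0}}$ through $x$. By Lemma \ref{fibers} we can
write $K=T_0\times H_1\times\dots\times H_q$ with indecomposable $H_l$. We claim that
$q=1$.

Place the cycles $\gamma_j$, $j\in J$, in the $A_0$-slice of $x_0$, so that $\gamma_V$
is a cycle on $K$. Let $\chi$ be the contraction of the smallest face of $\cone(K)$
containing $\gamma_V$ and the preimage of $F$. It contracts $C$ and the $A_0$-slice of
$x_0$, hence all the $A_0$-slices in $K$, which form an irreducible family. So
$\chi(x)=\chi(x')$. Since $x'$ is a generic point of $K$ over the algebraic closure of
$k(x)$, the map $\chi$ is constant. Then, by Lemma \ref{fibers} (a), the projection of
$\gamma_V$ to $H_l$ has degree at least $\dim H_l+1$. On the other hand
$\deg\gamma_V=h(F_{A_0})+1=\sum\dim H_l+1$ by Step 1. Thus $K=T_0\times H$ with $H$
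indecomposable, and
$$\dim H=e+\sum_{j\in J}t_j>t_i,$$
where $t_{s+1}=0$.

Write $L=T_0\times\prod T'_l$ as in Lemma \ref{fibers}. The subvarieties $K$ and
$T_0\times T_j$, $1\le j<i$, through $x$ are general fibers of contractions of $L$, so
each of them is the product of $T_0$ and of subvarieties of the $T'_l$. Being
indecomposable, each of $T_1,\dots,T_{i-1},H$ lies in a single factor $T'_l$.

The tangent spaces at $x$ of $K$ and of the $T_0\times T_j$ span a space which contains
the tangent space of the $A'$-slice and has an image of dimension $e$ in the tangent
space of $Z$. By (\ref{leaf}) it is $T_xL$, and
$\dim L=t_0+t_1+\dots+t_{i-1}+\dim H$. So the numbers $\dim T'_l$ are obtained by
partitioning $t_1,\dots,t_{i-1},\dim H$ into groups and adding up each group. Since
$\dim H>t_i$, the type of $\pi'$ is lexicographically greater than $(t_1,t_2,\dots)$,
a contradiction.

Hence $L=X$, and (\ref{leaf}) gives $n\le e+\dim G$, that is $e=\dim Z$.
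\par\medskip

{\bf Step 6}\quad\emph{Conclusion.}
\par\medskip
Fix a generic point $z\in Z$. By Step 5, for every $z'$ which is generic over $k(z)$
there is a generic $u\in U_2$ over $(z,z')$. So the fibers $G$ and $G'$ over $z$ and
$z'$ are joined by a curve of $V$.

Assume that $t_0>0$, and let $T\simeq T_0$ be a general fiber of $f$ in $G$. The
classes of $F$-good curves are clean. By Lemma \ref{fibers} (b), the inclusion of $T$
is joined by links to isomorphisms onto all the $\{0\}$-slices of $G$. By Steps 1 and
2, and because $i\ge1$, one of these is joined by a link to an isomorphism onto a
$\{0\}$-slice of $G'$. From there we reach all the $\{0\}$-slices of $G'$.
By Proposition \ref{split} we get $X\simeq T\times W$ with $\dim W=\kappa(F)>0$,
which is impossible since $X$ is indecomposable.

Therefore $t_0=0$, so $\kappa(F)=n$, and $m(F)=n+1$ by Step 1. By Lemma \ref{fibers}
(b) and Step 1, a generic pair of points of $X$ is joined by a chain of $F$-good
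curves. The components of a limit of $F$-good curves are $F$-good, so by
specialization the same holds for every pair of points.
\end{proof}

\section{Total index and lengths of extremal rays}

\begin{proof}[Proof of Theorems \ref{main} and \ref{relative}]
A cycle is $F$-full if and only if it is positive on every nonzero nef class which
vanishes on $F$, that is if and only if its image under $\f_F$ lies in the interior of
the cone of curves of the target. Let $X$ be indecomposable. By Theorem \ref{heavy} we
have $m(F)\le\kappa(F)$ if $\kappa(F)<n$, which is Theorem \ref{relative}, and
$m(0)\le n+1$. For a product, add the cycles obtained on the factors.
\end{proof}

\begin{proof}[Proof of Corollary \ref{total}]
Let $X=X_1\times\dots\times X_p$ with indecomposable factors, and let $\gamma$ be the
cycle of Theorem \ref{main}. If $-K_X\equiv\sum a_jL_j$ as in the definition of
$\tau_X$, then $L_j\cdot\gamma\ge1$ for every $j$, so $\sum a_j\le\deg\gamma\le n+p$.
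Thus $\tau_X\le n+p$, that is $p\ge\rho_X-c_X$.

Every $L_j$ is nontrivial on some factor, so $\tau_X\le\sum\tau_{X_l}$ and
$c_X\ge\sum c_{X_l}$. If $\rho_{X_l}\ge2$ then
$c_{X_l}\ge\rho_{X_l}-1\ge\rho_{X_l}/2$. If $\rho_{X_l}=1$ then $\tau_{X_l}$ is the
index of $X_l$, so by \cite{KO} either $X_l$ is a projective space and $c_{X_l}=0$, or
$c_{X_l}\ge1$. It is enough to take for $X'$ the product of the factors which are not
projective spaces.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lengths}]
In the given basis the cycle of Theorem \ref{main} has positive integer coordinates,
so its degree is at least $\sum_Rl(R)$.
\end{proof}

\begin{example}\label{sharp}
Fix $\iota,\rho\ge2$ and set $a=\iota+\rho-2$. Let $X$ be the fiber product over
$\proj^a$ of $\rho-1$ copies of $\proj(\Ol^{\oplus(\iota-1)}\oplus\Ol(1))$, so that
$n=\iota\rho-1$. The hyperplane class $H$ of $\proj^a$ and the tautological classes
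$\xi_1,\dots,\xi_{\rho-1}$ form a basis of the Picard group and span the nef cone, and
$$-K_X=\iota(H+\xi_1+\dots+\xi_{\rho-1}).$$
Thus $X$ is a Fano manifold with $\rho_X=\rho$ and $i_X=\iota$.

The locus of the ray on which all the $\xi_j$ vanish meets each fiber of
$X\to\proj^a$ in a product of hyperplanes. So it contains no fiber of the contraction
of any other ray, and therefore $X$ is indecomposable.

A cycle in the interior of $\cone(X)$ has degree at least $\iota\rho=n+1$, and
$\tau_X=n+1$. If $X\to Y$ forgets one of the projective bundles, then
$\dim Y=\iota(\rho-1)$, and a cycle whose image lies in the interior of $\cone(Y)$ has
at least this degree. So neither Theorem \ref{main} nor Theorem \ref{relative} can be
improved.
\end{example}

\end{document}
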